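# Groups satisfying a law have cost one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countably infinite group satisfying a nontrivial law has cost one, and hence vanishing first ℓ²-Betti number. If the group does not have finite exponent, it has fixed price one. This proves Nikolov's conjecture that infinite finitely generated residually finite groups with a law have rank gradient zero. The same method shows that finitely generated groups of cost greater than one without nontrivial finite normal subgroups satisfy no mixed identity. It also shows that random elements of a profinite group of positive rank gradient generate a free group, which answers a question of Nikolov.

## 1. Introduction

A *law* of a group is a nontrivial element of a free group that vanishes under every substitution from the group. Cost greater than one, positive first ℓ²-Betti number and positive rank gradient are three ways in which a group can resemble a nonabelian free group. These conditions do not force a free subgroup: there are torsion groups that satisfy them [O1, O2]. We prove that they do rule out every law.

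### Previous results

For amenable groups the problem is settled by the Ornstein–Weiss theorem, and for Kazhdan groups by the theorem of Hutchcroft and Pete [HP] that these have cost one. The best results that exploit a law are the following.

* Feldkamp and Kionke [FK] proved that free Burnside groups of large prime exponent have vanishing first ℓ²-Betti number.
* Donoso-Echenique and Silva [DS] proved in 2026 that free Burnside groups of large odd exponent have cost one. They also treat certain related quotients $H/H^n$.
* Nikolov [N] proved that a finitely generated *profinite* group of positive rank gradient satisfies no law. He conjectured the same for discrete residually finite groups [N, Conjecture 1]. He also asked whether a profinite group of positive rank gradient must contain a nonabelian free subgroup [N, Question 2], and proved this for pro-$p$ groups.

To our knowledge, even the vanishing of the first ℓ²-Betti number was open for general groups of finite exponent, and for general torsion-free groups with a law.

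### New results

Say that $\Gamma$ has *large amenable subgroups* if it has an infinite amenable subgroup or finite subgroups of unbounded order. This holds whenever $\Gamma$ does not have finite exponent, as one sees from its cyclic subgroups.

**Theorem A.** *Let $\Gamma$ be a countably infinite group satisfying a law.*

1. *$\Gamma$ has cost one. In particular $\beta_1^{(2)}(\Gamma)=0$.*
2. *If $\Gamma$ has large amenable subgroups, then $\Gamma$ has fixed price one.*

Write $d(\cdot)$ for the minimal number of generators, meaning topological generators in the profinite case.

**Corollary B** (Nikolov's conjecture). *Let $\Gamma$ be an infinite finitely generated residually finite group satisfying a law. Then $\Gamma$ has fixed price one. For every chain $(\Gamma_n)$ of finite index normal subgroups with trivial intersection,*
$$\frac{d(\Gamma_n)-1}{[\Gamma:\Gamma_n]}\longrightarrow 0 .$$

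A *mixed identity* of $\Gamma$ is a nontrivial element $w\in\Gamma*\langle z\rangle$ with $w(g)=1$ for all $g\in\Gamma$. The next theorem is an analogue of a result of Hull and Osin [HO] on acylindrically hyperbolic groups.

**Theorem C.** *Let $\Gamma$ be finitely generated, with no nontrivial finite normal subgroup. Suppose that $\operatorname{cost}(\Gamma)>1$, or that $\Gamma$ has large amenable subgroups and some free probability measure preserving action of cost greater than one. Then $\Gamma$ has no mixed identity.*

**Theorem D.** *Let $G$ be a finitely generated profinite group with*
$$\operatorname{RG}(G):=\inf_{V\le G\text{ open}}\frac{d(V)-1}{[G:V]}>0 .$$
*Then for every $m$, Haar-almost every tuple in $G^m$ is a basis of an abstract free subgroup.*

We do not decide whether the extra hypothesis in Theorem A(2) can be removed. For groups without large amenable subgroups, such as Tarski monsters, we obtain cost one but make no claim about fixed price.

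### The method

The strategy has a parallel in the work of Ginzburg and Shusterman [GS] on profinite surface groups. They use the pigeonhole principle to find many elements with the same image. Either the ratios of these elements lie in a given subgroup, and their problem is solved directly, or a maximality property of that subgroup reduces the problem to a free product.

We run a similar dichotomy with cosets and double cosets as the pigeonholes. A repeated value produces many short "detours" for an element $x$, and these allow $x$ to be added to a graphing at almost no cost. If there are no repetitions, $x$ behaves like a free generator over the subgroup. So the subgroup of *all* elements that can be added at no cost either is the whole group or behaves like a proper free factor. A law excludes the second alternative. No theorem of [GS] is used.

Detours of length one give Gaboriau's classical infinite-intersection criterion [G1]. Lemma 1 is in the spirit of large-angle arguments in Bowditch's fine graphs [B]. Lemma 3 is a sampling argument of the kind used for locally decodable codes [KT]. The use of a sparse connected set in Section 4 follows [HP].

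### Conventions and quoted results

Actions are right actions preserving a standard probability space $(X,\mu)$, and null sets are ignored. For a free action of $\Gamma$, a *graphing* is a countable family $\Phi=(A_i,s_i)$ with $A_i\subseteq X$ Borel and $s_i\in\Gamma$. Its edges join $y$ to $ys_i$ for $y\in A_i$, and its cost is $\sum_i\mu(A_i)$.

We write $R_\Phi$ for the equivalence relation generated by $\Phi$, and $R_K$ for the orbit relation of $K\le\Gamma$. The cost of the action is the infimum of the costs of graphings with $R_\Phi=R_\Gamma$. The cost of $\Gamma$ is the infimum over all free actions. *Fixed price one* means that every free action has cost one.

We use the following results.

* **(F1)** Free actions of infinite groups have cost at least one. Free actions of amenable groups have cost at most one [G1, KM].
* **(F2)** $\beta_1^{(2)}(\Gamma)\le\operatorname{cost}(\Gamma)-1$ for countably infinite $\Gamma$ [G2].
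* **(F3)** Countably infinite groups with property (T) have cost one [HP].
* **(F4)** For a finitely generated infinite group and a chain as in Corollary B, the limit of $(d(\Gamma_n)-1)/[\Gamma:\Gamma_n]$ equals the cost of the action on $\varprojlim\Gamma/\Gamma_n$, minus one [AN].
* **(F5)** A countable group without property (T) acts isometrically on a real Hilbert space with unbounded orbits. On a real Hilbert space the kernel $e^{-\tau\|u-v\|^2}$ is positive definite for every $\tau>0$ [BHV].
* **(F6)** A Borel graph of bounded degree has a proper Borel colouring with finitely many colours [KST].
* **(F7)** Finitely generated residually finite groups of finite exponent are finite [Z1]. Torsion profinite groups are locally finite [Z2].

Fact (F7) is needed only for Corollary B and Theorem D.

## 2. The dichotomy

In this section $H$ is any group, possibly uncountable, and $K\le H$. A sequence *escapes* if it takes each value only finitely often. Thus a sequence that does not escape has a constant subsequence.

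The *positions* of a factorisation
$$x=k_0s_1k_1\cdots s_rk_r$$
are the elements $p_i=k_0s_1\cdots s_{i-1}k_{i-1}$ for $1\le i\le r$. If we view the factorisation as a path from $1$ to $x$, then $p_i$ is the point at which the step $s_i$ begins. We call the $s_i$ the *letters* and the $k_i$ the *syllables*.

**Definition.** An element $x\in H$ is *linked to $K$* if $x\in K$, or if there are $r\ge1$, fixed letters $s_1,\dots,s_r\in H$, and factorisations
$$x=k_{0,j}\,s_1\,k_{1,j}\cdots s_r\,k_{r,j}\qquad(j\in\mathbb N,\ k_{i,j}\in K)\tag{1}$$
whose positions satisfy both of the following conditions:

* the sequence $p_{1,j}$ escapes in $H$;
* for $2\le i\le r$, the sequence $p_{i,j}K$ escapes in $H/K$.

We call the factorisations (1) *detours*, and the cosets $p_{i,j}K$ with $2\le i\le r$ their *inner cosets*. Every sequence of positions escapes. By passing to a subsequence, we may and always will assume that **different detours have disjoint sets of positions and disjoint sets of inner cosets**.

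We record two observations.

**(a)** *If $x$ is linked to $K$, so is $x^{-1}$.* Inverting (1) gives factorisations of $x^{-1}$ with positions
$$p'_{i,j}=x^{-1}p_{r+1-i,j}\,s_{r+1-i}.$$
The sequence $p'_{1,j}$ escapes. For $i\ge2$, the sequence $p'_{i,j}K=x^{-1}p_{r+2-i,j}K$ escapes as well.

**(b)** *If $x$ is not linked to $K$, the map $k\mapsto kxK$ is finite-to-one on $K$.* Suppose that distinct elements $k_1,k_2,\dots$ have the same image. The ratios $u_j=k_1^{-1}k_j$ then lie in $K\cap xKx^{-1}$. So the factorisations $x=u_j\,x\,(x^{-1}u_j^{-1}x)$ are detours with $r=1$.

**Lemma 1.** *Let $x_1,\dots,x_r\in H$ be elements that are not linked to $K$, and let $k_{1,j},\dots,k_{r-1,j}$ be escaping sequences in $K$. Put*
$$g_j=x_1k_{1,j}x_2\cdots k_{r-1,j}x_r .$$
*If $r\ge2$, the sequence of double cosets $Kg_jK$ escapes. In particular, for every $r\ge1$, we have $g_j\notin K$ for all large $j$.*

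*Proof.* The last assertion is clear for $r=1$. We prove the first by induction on $r\ge2$.

If it fails, then along a subsequence $g_j=a_j\gamma b_j$, with $\gamma$ fixed and $a_j,b_j\in K$. Rearranging gives
$$x_1^{-1}=k_{1,j}\,x_2\,k_{2,j}\cdots x_r\,b_j^{-1}\,\gamma^{-1}\,a_j^{-1}.$$
These factorisations have the $r$ fixed letters $x_2,\dots,x_r,\gamma^{-1}$. Their first position $k_{1,j}$ escapes. Their inner cosets are
$$k_{1,j}x_2k_{2,j}\cdots x_iK\qquad(2\le i\le r).$$
For $i=2$ this sequence escapes by (b). For $3\le i\le r$, the double cosets $Kx_2k_{2,j}\cdots x_iK$ escape by induction, so the cosets escape too.

Hence $x_1^{-1}$ is linked to $K$. By (a), so is $x_1$, a contradiction. ∎

Call sequences $c_{1,j},\dots,c_{M,j}$ *generic* if each of them escapes and so does each ratio $c_{i,j}^{-1}c_{i',j}$ with $i\ne i'$. Every infinite group contains $M$ generic sequences, for any $M$. To find them, exhaust a countably infinite subgroup by increasing finite symmetric sets $F_j$, and choose $c_{i,j}$ in that subgroup outside $F_j\cup\bigcup_{i'<i}c_{i',j}F_j$.

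**Lemma 2.** *If $H$ satisfies a law and $K$ is infinite, then every element of $H$ is linked to $K$.*

*Proof.* Suppose that $x$ is not linked to $K$. By (a), neither is $x^{-1}$. Let $w(z_1,\dots,z_m)$ be a law, written as a reduced word. Choose $2m$ generic sequences $a_{i,j},b_{i,j}$ in $K$ and substitute
$$z_i=a_{i,j}\,x\,b_{i,j}^{-1}.$$

Omit the index $j$ from the notation. Between two consecutive occurrences of $x^{\pm1}$ in the resulting product stands one of
$$b_i^{-1}a_{i'},\qquad a_i^{-1}b_{i'},\qquad b_i^{-1}b_{i'},\qquad a_i^{-1}a_{i'}.$$
In the last two cases $i\neq i'$, because $w$ is reduced. So all these sequences escape. The two outermost factors lie in $K$. By Lemma 1 the value of $w$ lies outside $K$ for large $j$. But this value is $1$, a contradiction. ∎

Call a subgroup $\Lambda\le H$ *saturated* if it contains every element linked to it. For a saturated subgroup, Lemma 1 applies to arbitrary elements $x_i\notin\Lambda$.

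## 3. Detours are cheap

Fix a free action of a countable group $\Gamma$ on $(X,\mu)$. Put
$$\theta(r,t)=\min_{0\le\varepsilon\le1}\big(r\varepsilon+(1-\varepsilon^r)^t\big).$$
For fixed $r$, we have $\theta(r,t)\to0$ as $t\to\infty$.

**Lemma 3.** *Let $P_1,\dots,P_t\subseteq\Gamma$ be pairwise disjoint sets, each of size at most $r$. There is a Borel set $A\subseteq X$ such that the set $B=\{y: yP_j\not\subseteq A\text{ for all }j\}$ satisfies*
$$r\mu(A)+\mu(B)\le\theta(r,t).$$

*Proof.* Let $D=\bigcup_j P_j$. By freeness and (F6), there is a finite Borel partition of $X$ such that, for each $y$, the points $yg$ with $g\in D$ lie in different parts.

Put each part into $A$ independently with probability $\varepsilon$. For each $y$, the $t$ events $yP_j\subseteq A$ are independent, and each has probability at least $\varepsilon^r$. So the expectation of $r\mu(A)+\mu(B)$ is at most $r\varepsilon+(1-\varepsilon^r)^t$. Take the optimal $\varepsilon$ and an outcome that does not exceed the expectation. ∎

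For $K\le\Gamma$ and $g\in\Gamma$, define
$$|g|_K=\inf\{\operatorname{cost}\Phi:\ (y,yg)\in R_K\vee R_\Phi\text{ for almost every }y\}.$$
This function takes values in $[0,1]$ and vanishes on $K$. It satisfies $|g^{-1}|_K=|g|_K$ and $|gh|_K\le|g|_K+|h|_K$.

**Lemma 4.** *Suppose that $x=k_{0,j}s_1k_{1,j}\cdots s_rk_{r,j}$ for $1\le j\le t$, with arbitrary $k_{i,j}\in\Gamma$, and that these factorisations have pairwise disjoint sets of positions. Then*
$$|x|_K\le\theta(r,t)+\sum_{i,j}|k_{i,j}|_K .$$

*Proof.* Apply Lemma 3 to the sets of positions $P_j$. Take the graphing
$$(A,s_1),\dots,(A,s_r),\ (B,x),$$
together with nearly optimal graphings for all the $k_{i,j}$. If $y\in B$, an edge joins $y$ to $yx$. Otherwise $yP_j\subseteq A$ for some $j$, and the $j$-th factorisation connects $y$ to $yx$. ∎

**Lemma 5.** *Suppose that $\Gamma$ satisfies a law, that $K\le\Gamma$ is infinite, and that $R_K\subseteq R_\Phi$. Then the action of $\Gamma$ has cost at most $\operatorname{cost}\Phi$.*

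*Proof.* By Lemmas 2 and 4, $|x|_K=0$ for every $x\in\Gamma$. Enumerate $\Gamma=\{x_1,x_2,\dots\}$. For each $i$, add to $\Phi$ a graphing of cost less than $2^{-i}\varepsilon$ that, together with $R_K$, connects almost every $y$ to $yx_i$. The result generates $R_\Gamma$, and $\varepsilon>0$ is arbitrary. ∎

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. Let $\Gamma^*=\Gamma^{\mathbb N}/\mathcal U$ be the ultrapower, with $\Gamma$ embedded diagonally. For $g\in\Gamma^*$ we write $(g(n))_n$ for a representing sequence, taken constant if $g\in\Gamma$.

Any finite system of equations and inequations that holds in $\Gamma^*$ holds in $\mathcal U$-almost every coordinate. Every law and every mixed identity of $\Gamma$ holds in $\Gamma^*$.

**Lemma 6.** *Suppose that $\Gamma$ has large amenable subgroups. There is an infinite saturated subgroup $\Lambda\le\Gamma^*$ with the following property. For every finite $S\subseteq\Gamma\cap\Lambda$ and every $\varepsilon>0$, some graphing $\Phi$ of cost less than $1+\varepsilon$ satisfies $R_{\langle S\rangle}\subseteq R_\Phi$.*

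*Proof.* Choose amenable subgroups $K_n\le\Gamma$, possibly infinite, with $|K_n|\ge n$. Put
$$\|g\|=\lim_{n\to\mathcal U}|g(n)|_{K_n},\qquad \Lambda=\{g\in\Gamma^*:\|g\|=0\}.$$
Then $\Lambda$ is a subgroup. It contains the infinite group $\prod_n K_n/\mathcal U$.

Suppose that $x$ has detours with $r$ letters and with syllables in $\Lambda$. Fix $t$ of them. In $\mathcal U$-almost every coordinate they give factorisations of $x(n)$ with disjoint sets of positions. Lemma 4 yields $\|x\|\le\theta(r,t)$. Since $t$ is arbitrary, $x\in\Lambda$. So $\Lambda$ is saturated.

Finally, let $S\subseteq\Gamma\cap\Lambda$ be finite. For some $n$ we have $\sum_{s\in S}|s|_{K_n}<\varepsilon/2$. By (F1), $R_{K_n}$ is generated by a graphing of cost less than $1+\varepsilon/2$. The union of the corresponding graphings is the required $\Phi$. ∎

**Proof of Theorem A(2).** If $\Gamma$ is locally finite, it is amenable and (F1) applies. Otherwise choose a finite set $S$ generating an infinite subgroup. Fix any free action, and let $\Lambda$ be given by Lemma 6. By Lemma 2, $\Lambda=\Gamma^*$. So Lemma 6, followed by Lemma 5 with $K=\langle S\rangle$, shows that the action has cost at most $1+\varepsilon$ for every $\varepsilon>0$. ∎

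**Proof of Corollary B.** By (F7), $\Gamma$ does not have finite exponent. Apply Theorem A(2) and (F4). ∎

## 4. Cost one in general

We now prove Theorem A(1). There may be no large amenable subgroup to start from. In its place we use a sparse, almost invariant random subset of $\Gamma$.

### 4.1. Reductions

It suffices to treat finitely generated groups. Indeed, we may assume that $\Gamma$ is not locally finite, so it has an infinite finitely generated subgroup $K$. Suppose that $K$ has a free action $Y$ of cost less than $1+\varepsilon$. Let $X$ be the product of the coinduced $\Gamma$-action with the Bernoulli action on $[0,1]^\Gamma$. Then $X$ is free and has a $K$-equivariant factor map onto $Y$. A generating graphing of $Y$ pulls back to a graphing of the same cost that generates $R_K$ on $X$. By Lemma 5, $\operatorname{cost}(\Gamma)<1+\varepsilon$.

So let $\Gamma$ be infinite, satisfy a law, and be generated by a finite set $S$ of size $d$. By (F3) we may assume that $\Gamma$ does not have property (T). Fix $0<\delta<1$. We will construct a free action of cost at most $1+(3d+3)\delta$.

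### 4.2. The actions

By (F5), $\Gamma$ acts isometrically on a real Hilbert space with unbounded orbits. Writing this action on the left, put $\ell(g)=\|g\cdot0\|$. The function $\ell$ is symmetric and subadditive, so
$$L=\Big\{g\in\Gamma^*:\lim_{n\to\mathcal U}\ell(g(n))<\infty\Big\}$$
is a subgroup containing $\Gamma$. It has infinite index in $\Gamma^*$, because an unbounded orbit contains, for all $M$ and $n$, a set of $M$ points at pairwise distances at least $n$.

For $\tau>0$, let $(\xi_g)_{g\in\Gamma}$ be the centred Gaussian field with covariance
$$\mathbb E\,\xi_g\xi_h=e^{-\tau\ell(g^{-1}h)^2}.$$
Let $(U_g)_{g\in\Gamma}$ be independent uniform variables in $[0,1]$, independent of $\xi$. Let $(X_\tau,\mu_\tau)$ be the probability space of configurations $y=(\xi_g,U_g)_{g\in\Gamma}$. The action $(yh)_g=y_{hg}$ preserves $\mu_\tau$, and it is essentially free because of the labels $U_g$.

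Choose $q$ so that a standard normal variable exceeds $q$ with probability $\delta$. Call $g$ *open* if $\xi_g>q$. Let $O\subseteq X_\tau$ be the event that $1$ is open. Then $\mu_\tau(O)=\delta$, and $g$ is open in $y$ exactly when $yg\in O$.

For a bounded quantity $f(\tau,n)$, write
$$\operatorname{Lim}f=\limsup_{\tau\to0}\ \lim_{n\to\mathcal U}f(\tau,n).$$
Finitely many inequalities $\operatorname{Lim}f_i<c_i$ imply that there is one pair $(\tau,n)$ with $f_i(\tau,n)<c_i$ for all $i$. Moreover, $n$ can be taken in any prescribed member of $\mathcal U$.

For $g,h\in\Gamma^*$, the covariance of $\xi_{g(n)}$ and $\xi_{h(n)}$ converges in this iterated limit to $1$ if $gL=hL$, and to $0$ otherwise. Convergence of covariances gives convergence in law of centred Gaussian vectors, and no marginal has an atom at $q$. We obtain the following.

> **(∗)** For finitely many $g\in\Gamma^*$, the joint law of the events "$g(n)$ is open" converges to the law in which each left coset of $L$ is declared open independently with probability $\delta$.

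### 4.3. Moving inside an open coset

Let $\Phi_0=\{(O,s):s\in S\}$, a graphing of cost $d\delta$. For $g\in\Gamma$ put
$$c_\tau(g)=\inf\{\operatorname{cost}\Psi:\ (y,yg)\in R_{\Phi_0\cup\Psi}\text{ for almost every }y\in O\}.$$

**Lemma 7.** *For every $k\in L$, we have $\operatorname{Lim}c_\tau(k(n))=0$.*

*Proof.* Suppose first that $k\notin\Gamma$. The group $L$ satisfies a law and $\Gamma\le L$ is infinite. By Lemma 2 applied in $L$, the element $k$ has detours with letters $s_1,\dots,s_r\in L$ and syllables in $\Gamma$.

Fix $t$ of these detours, and write each syllable as a word in $S^{\pm1}$. We obtain $t$ paths from $1$ to $k$ in $L$. Each consists of $S^{\pm1}$-steps and of the $r$ steps $s_i$. Let $D\subseteq L$ be the finite set of all their vertices.

For $\mathcal U$-almost every $n$, the $n$-th coordinates form paths from $1$ to $k(n)$ with disjoint sets of positions. Let $A,B\subseteq X_\tau$ be given by Lemma 3 for these sets. Put
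$$B'=\{y\in O:\ yg(n)\notin O\text{ for some }g\in D\}.$$
Since $D\subseteq L$, statement (∗) gives $\operatorname{Lim}\mu_\tau(B')=0$.

Let $\Psi$ consist of $(A,s_i(n))$ for $1\le i\le r$, and of $(B\cup B',k(n))$. Suppose that $y\in O\setminus(B\cup B')$, and start the paths at $y$. All their $S^{\pm1}$-steps are edges of $\Phi_0$. On at least one path, the remaining $r$ steps are edges of $\Psi$. So $\Phi_0\cup\Psi$ connects every $y\in O$ to $yk(n)$. Therefore $\operatorname{Lim}c_\tau(k(n))\le\theta(r,t)$, and we let $t\to\infty$.

If $k\in\Gamma$, use a single path of $S^{\pm1}$-steps, define $B'$ in the same way, and take $\Psi=\{(B',k)\}$. ∎

### 4.4. Moving between open cosets

We make the following choices, in order.

1. Choose $M$ with $(1-\delta)^M<\delta$, and elements $h_1,\dots,h_M\in\Gamma^*$ in different left cosets of $L$. Put
$$E=\{h_i^{-1}sh_{i'}: s\in S,\ 1\le i,i'\le M\}.$$
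2. By Lemma 2 applied to $L\le\Gamma^*$, each $x\in E\setminus L$ has a sequence of detours with syllables in $L$. Let $r\ge1$ bound their numbers of letters, and let $T\subseteq\Gamma^*$ be the finite set of all these letters.
3. Choose $0<\varepsilon<1$ with $|T|\varepsilon<\delta$. Then choose $t$ with $|E|\,(1-(\delta\varepsilon)^r)^t<\delta$.
4. Keep $t$ detours for each $x\in E\setminus L$. Let $F\subseteq L$ be the finite set consisting of their syllables and the elements of $E\cap L$.

Call $g\in\Gamma$ *marked* if $U_g\le\varepsilon$. Let $W\subseteq X_\tau$ be the event that $1$ is marked.

For a given $n$, call a detour with letters $s_i$ and positions $p_i$ *usable* if every $p_i(n)$ is marked and every $(p_is_i)(n)$ is open. For $x\in E\setminus L$, let $B_x\subseteq X_\tau$ be the event that $1$ and $x(n)$ are open but none of the $t$ detours of $x$ is usable.

Consider the limit law in (∗). The cosets $p_is_iL$ of a detour are its inner cosets, followed by $xL$. So on $B_x$, each detour has an unmarked position or an inner coset that is not open. Different detours of $x$ have disjoint sets of positions and disjoint sets of inner cosets, so these $t$ failure events are independent. Each has probability at most $1-(\delta\varepsilon)^r$. Hence
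$$\operatorname{Lim}\sum_{x\in E\setminus L}\mu_\tau(B_x)<\delta.\tag{2}$$

Let $C_i$ be the event that $i$ is the least index for which $h_i(n)$ is open, and put $C=\bigcup_iC_i$. By (∗),
$$\operatorname{Lim}\mu_\tau(X_\tau\setminus C)=(1-\delta)^M<\delta.\tag{3}$$

By (2), (3) and Lemma 7, we can fix $\tau$ and $n$ such that
$$\sum_{x\in E\setminus L}\mu_\tau(B_x)<\delta,\qquad \mu_\tau(X_\tau\setminus C)<\delta,\qquad \sum_{k\in F}c_\tau(k(n))<\delta .$$
We also require that the finitely many equations defining the elements of $E$, the chosen detours and their vertices hold in coordinate $n$.

### 4.5. The graphing

Let $\Phi$ be the union of the following graphings on $X_\tau$.

| Graphing | Cost at most |
|---|---|
| $\Phi_0$ | $d\delta$ |
| a graphing that, together with $\Phi_0$, connects $y$ to $yk(n)$ for all $y\in O$ and $k\in F$ | $\delta$ |
| $(W,u(n))$ for $u\in T$ | $\delta$ |
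| $(B_x,x(n))$ for $x\in E\setminus L$ | $\delta$ |
| $(C_i,h_i(n))$ for $1\le i\le M$ | $1$ |
| $(\{y: y\notin C\text{ or }ys\notin C\},\,s)$ for $s\in S$ | $2d\delta$ |

**Claim.** *If $x\in E$, and both $y$ and $yx(n)$ lie in $O$, then $\Phi$ connects them.*

For $x\in L$ this follows from the first two rows. For $x\notin L$ and $y\in B_x$ it follows from the fourth row. In the remaining case some detour of $x$ is usable. Each of its syllables starts at an open point, so it can be traversed using the first two rows. Each of its letters starts at a marked point, so it is an edge from the third row. This proves the claim.

Now let $s\in S$ and $y\in X_\tau$. If $y\notin C$ or $ys\notin C$, the last row joins $y$ to $ys$. Otherwise $y\in C_i$ and $ys\in C_{i'}$ for some $i,i'$. The fifth row joins $y$ to $yh_i(n)\in O$, and joins $ys$ to $ysh_{i'}(n)\in O$. These two points of $O$ are connected by the claim, applied to $x=h_i^{-1}sh_{i'}$.

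Thus $R_\Phi=R_\Gamma$, and $\operatorname{cost}(\Gamma)\le1+(3d+3)\delta$. Letting $\delta\to0$ and using (F1) and (F2) proves Theorem A(1). ∎

## 5. Mixed identities

To apply Lemma 1 to words with constants, we must conjugate the constants out of the saturated subgroup.

**Lemma 8.** *Let $\Lambda\le H$ be saturated. Let $\Delta\le H$ be a subgroup such that $\Delta\cap\Lambda$ is infinite and $\Delta\not\subseteq\Lambda$. Then $N=\bigcap_{h\in\Delta}h\Lambda h^{-1}$ is finite. For every finite $E\subseteq H\setminus N$, there is $h\in\Delta$ with $h^{-1}Eh\cap\Lambda=\varnothing$.*

*Proof.* By observation (b), $\Lambda\cap h\Lambda h^{-1}$ is finite whenever $h\notin\Lambda$. So $N$ is finite.

Since $\Delta$ normalises $N$, we may replace $E$ by a $\Delta$-conjugate for which $E_0=E\cap\Lambda$ is as small as possible. Suppose that there is $g_0\in E_0$. As $g_0\notin N$, there is $u\in\Delta$ with $u^{-1}g_0u\notin\Lambda$. Necessarily $u\notin\Lambda$.

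Choose a maximal subset $E_1\subseteq E_0$, possibly empty, whose centraliser $Z$ in $\Delta\cap\Lambda$ is infinite. Take distinct elements $k_j\in Z$. For $g\in E$, consider
$$g_j=u^{-1}k_j^{-1}\,g\,k_ju .$$

* If $g\notin\Lambda$, then $g_j\notin\Lambda$ for large $j$, by Lemma 1 with $r=3$.
* If $g\in E_0\setminus E_1$, then the centraliser of $g$ in $Z$ is finite. So $k_j^{-1}gk_j$ is an escaping sequence in $\Lambda$. By Lemma 1 with $r=2$, we have $g_j\notin\Lambda$ for large $j$.
* If $g\in E_1$, then $g_j=u^{-1}gu$.

So for large $j$, only elements of $E_1\setminus\{g_0\}$ can be conjugated into $\Lambda$ by $k_ju$. This contradicts the minimality of $E_0$. ∎

**Proof of Theorem C.** If $\operatorname{cost}(\Gamma)>1$, then by Theorem A(1) the group $\Gamma$ does not have finite exponent. So in both cases $\Gamma$ has large amenable subgroups and a free action of cost greater than one.

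Let $\Lambda\le\Gamma^*$ be given by Lemma 6 for this action. Since $\Gamma$ is finitely generated and the cost exceeds one, there is $x\in\Gamma\setminus\Lambda$. Apply Lemma 8 with $H=\Delta=\Gamma^*$. The group $N\cap\Gamma$ is finite and normal in $\Gamma$, so it is trivial.

Suppose that
$$w=g_0z^{m_1}g_1\cdots z^{m_l}g_l$$
is a mixed identity in reduced form. Thus $l\ge1$, all $m_i\ne0$, and only $g_0$ and $g_l$ may be trivial. Lemma 8 gives $h\in\Gamma^*$ with $h^{-1}g_ih\notin\Lambda$ for every nontrivial $g_i$. Take two generic sequences $a_j,b_j$ in $\Lambda$ and substitute
$$z=h\,a_jxb_j^{-1}h^{-1}.$$

Up to factors from $\Lambda$ at its two ends, $h^{-1}w(z)h$ is an alternating product as in Lemma 1. Its fixed factors are $x^{\pm1}$ and the nontrivial elements $h^{-1}g_ih$. Between them stand the escaping sequences $a_j^{\pm1}$, $b_j^{\pm1}$ and $(b_j^{-1}a_j)^{\pm1}$. Hence $w(z)\neq1$ for large $j$. This is a contradiction, since $w$ holds in $\Gamma^*$. ∎

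## 6. Profinite groups

We prove Theorem D. Since $\operatorname{RG}(G)>0$, the group $G$ is infinite. It is topologically finitely generated, so by (F7) it contains an element $a$ of infinite order. Let $S$ be a finite topological generating set containing $a$. Let $\Delta$ be the countable dense subgroup that $S$ generates abstractly.

**Step 1: a saturated subgroup.** Let $G$ act on itself by right translation, with Haar measure. A *clopen graphing* is a finite family $(A_i,s_i)$ with $A_i\subseteq G$ clopen and $s_i\in G$. It *realises* $g\in G$ if its edges, together with all edges from $y$ to $ya$, connect every $y\in G$ to $yg$.

Let $|g|$ be the infimum of the costs of clopen graphings that realise $g$. This function is symmetric and subadditive. So $\Lambda=\{g\in G:|g|=0\}$ is an abstract subgroup, and it contains $a$.

In the proof of Lemma 3 we may use the partition into cosets of an open normal subgroup that separates the elements of $D$. The sets $A$ and $B$ are then clopen. Hence Lemma 4 holds for $|\cdot|$, with the same proof. It follows that $\Lambda$ is saturated in $G$.

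**Step 2: $\Delta\not\subseteq\Lambda$.** This step adapts the argument of [AN]. Suppose that $S\subseteq\Lambda$, and let $\varepsilon>0$. Some clopen graphing $(A_i,s_i)$ of cost less than $\varepsilon$ realises every element of $S$, and hence every element of $\Delta$. Choose an open normal subgroup $V$ such that each $A_i$ is a union of cosets of $V$.

Form a finite labelled graph $\mathcal Y$ with vertex set $G/V$. It has an edge labelled $a$ from $yV$ to $yaV$ for every coset $yV$. It also has an edge labelled $s_i$ from $yV$ to $ys_iV$ whenever $yV\subseteq A_i$. There are fewer than $(1+\varepsilon)[G:V]$ edges.

For $g\in\Delta$, a path from $1$ to $g$ in $G$ projects to a path from $V$ to $gV$ in $\mathcal Y$ whose labels multiply to $g$. So $\mathcal Y$ is connected. Moreover, the image of the label homomorphism $\pi_1(\mathcal Y,V)\to V$ contains the dense subgroup $\Delta\cap V$. Therefore
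$$d(V)\le\operatorname{rank}\pi_1(\mathcal Y)<\varepsilon[G:V]+1 .$$
For $\varepsilon<\operatorname{RG}(G)$ this is a contradiction.

Lemma 8 now applies with $H=G$. The finite group $N\le\Lambda$ is normalised by the dense subgroup $\Delta$, so it is normal in $G$.

**Step 3: no word vanishes with positive probability.** We show that for every nontrivial reduced word $w(z_1,\dots,z_m)$, the closed set
$$Y_w=\{\mathbf g\in G^m:w(\mathbf g)\in N\}$$
is null. There are only countably many words, so this proves the theorem.

Let $w$ be a shortest counterexample. It is cyclically reduced, because $N$ is normal. After renaming the variables, $z_1^{\pm1}$ occurs $l\ge1$ times in $w$. If $l=1$, then $w(\mathbf g)$ is Haar distributed and $Y_w$ is null. So $l\ge2$.

Introduce a new variable $u$. The word $w(z_1u,z_2,\dots,z_m)$ is conjugate to
$$u^{e_1}v_1u^{e_2}v_2\cdots u^{e_l}v_l,\qquad e_i=\pm1,$$
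where $v_1\cdots v_l$ is a cyclic permutation of $w$ cut into $l$ pieces. An empty piece would require $z_1z_1^{-1}$ to occur in the cyclic word $w$, which is impossible. So each $v_i$ is a nontrivial reduced word shorter than $w$, and each $Y_{v_i}$ is null.

Put $k_j=a^{j!}$. These are distinct elements of $\Lambda$, and they converge to $1$ in $G$. Fix $h\in\Delta$. Translation is continuous in $L^1(G^m)$, so the measure of the set of $\mathbf g\in Y_w$ that fail the condition
$$(g_1hk_jh^{-1},g_2,\dots,g_m)\in Y_w\tag{4}$$
tends to zero as $j\to\infty$. By Fatou's lemma, almost every $\mathbf g\in Y_w$ satisfies (4) for infinitely many $j$.

The group $\Delta$ is countable and $Y_w$ has positive measure. So we can choose $\mathbf g\in Y_w$ that has this property for every $h\in\Delta$ and satisfies $v_i(\mathbf g)\notin N$ for all $i$.

By Lemma 8 there is $h\in\Delta$ such that $c_i=h^{-1}v_i(\mathbf g)h\notin\Lambda$ for all $i$. By (4) and the normality of $N$,
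$$k_j^{e_1}c_1k_j^{e_2}c_2\cdots k_j^{e_l}c_l\in N\subseteq\Lambda$$
for infinitely many $j$. This contradicts Lemma 1. ∎
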